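\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{Packet Filter Queries and the Curse of Dimensionality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sets of $n$ packet filters, each specifying a prefix in each of
$d$ header fields. Known data structures of near-linear size pay a factor
of about $\log n$ in query time for every additional field. Our main result
is that subtraction cannot remove these factors: in linear space, finding
the total weight of the filters that match a packet requires adding or
subtracting $\Omega((\log n/\log\log n)^{d-1})$ stored values, however those
values are precomputed. The same bound holds for static orthogonal range
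searching in the group model, and the method gives a polynomial bound for
halfplanes. We also prove a tight bound with exponent $d$ for the dynamic
problem, and a cell-probe bound of $\log^{d-1-o(1)}n$ for classifying
packets by parallel lookups.
\end{abstract}

\section{Introduction}

Routers and firewalls decide what to do with a packet by comparing several
fields of its header with a database of filters. Geometrically the filters
are boxes, the packet is a point, and the task is to summarize the boxes
that contain the point. For two fields with values in $[0,U-1]$, Eppstein
and Muthukrishnan~\cite{EM} found the matching filter of highest priority
in time $O(\log_x U)$ and space $O(nx\log_x U)$, for any parameter $x$.
They observed that their structure adapts to other decomposable queries,
and they left open the higher dimensional and dynamic versions of the
problem.

There is a standard way to add a field, or to allow updates, and it costs
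another logarithmic factor each time. Whether this growth is necessary is a
basic question both in packet classification~\cite{GM} and in range
searching. It is known to be necessary for structures that store filters,
or sums of their weights, and never cancel one stored value against
another. Once subtraction or arbitrary encoding is allowed, the known
static lower bounds stop growing at two dimensions.

In this paper we prove lower bounds that allow subtraction or encoding and
have the correct exponent in every dimension. We first define the problems
(Section~\ref{sec:problems}), state the results
(Section~\ref{sec:results}), and outline the proofs
(Section~\ref{sec:tech}). The details occupy Sections~\ref{sec:filters}
to~\ref{sec:lookup}.

\subsection{Packet Filter Query Problems}
\label{sec:problems}

A {\em packet} is a point of $[0,U-1]^d$, where $U$ is a power of two. A
{\em filter} specifies a binary prefix for each coordinate, and
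{\em matches} the packets having all of these prefixes. Lower bounds for
such filters also apply to arbitrary boxes. Throughout, $d$ is fixed, $n$
is sufficiently large, $U=n^{O(1)}$, and logarithms are binary. Hidden
constants depend only on $d$, unless another parameter is said to be
constant.

\begin{description}
\item[Static Sum Problem.]
Each filter has an integer weight, such as a charge to be billed, and a
query asks for the total weight of the filters matching a packet. A
{\em static structure} with $s$ cells, query cost $t$, and coefficient
bound $\Delta\ge1$ chooses, for every assignment of weights, $s$ real
numbers to store. The answer to each query must be a linear combination of
at most $t$ of them, with integer coefficients of absolute value at most
$\Delta$.

\item[Dynamic Sum Problem.]
The set of filters is fixed, and the weights change. Each cell of a
{\em dynamic structure} holds a fixed linear combination of the weights,
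and each weight occurs in at most $t_u$ cells. Each query is answered by a
fixed linear combination of at most $t_q$ cells. All coefficients are real
and have absolute value at most $\Delta$, where $\Delta\ge1$. Space is
unlimited.

\item[Parallel Classification Problem.]
The filters are encoded arbitrarily in $s$ cells of $w\ge\log s$ bits. A
packet determines a list of {\em lookups}. Each lookup is an arbitrary
deterministic computation that makes between $1$ and $k$ adaptive probes
and sees only the cells that it probes itself. It returns a matching filter
or nothing, and a matching filter of highest priority, if there is one,
must be among those returned. The cost $T$ is the largest total number of
probes made for one packet.
\end{description}

In the static problem the preprocessing need not be linear. The choice of
cells and coefficients is free of charge, and may depend on all the
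weights. A query that adds or subtracts $t$ stored values, repetitions
allowed, has $\Delta\le t$; this is the static {\em group model} as studied
in~\cite{GPRW}. The dynamic model is the oblivious group
model~\cite{Fre82,Lar14}, in which $\Delta$ is called the multiplicity. The
third model describes a classifier that searches several tables and passes
the results to a priority encoder, as in tuple space search~\cite{SSV}.

\subsection{Our Results}
\label{sec:results}

Write $s=\sigma n$ with $\sigma\ge1$. We prove the following worst-case
bounds, of which the first is our main result.

\begin{itemize}
\item {\em Static Sum Problem.} Every static structure has
\[
t=\Omega\left(\Bigl(\frac{\log n}{\sigma\log(\Delta\log n)}\Bigr)^{d-1}\right).
\]
In the group model with linear space this gives
$t=\Omega((\log n/\log\log n)^{d-1})$, and $O(\log^{d-1}n)$ is achievable.
The lower bound also holds for sums of weighted points in a query box.

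\item {\em Dynamic Sum Problem.} Every dynamic structure has
\[
t_q=\Omega\left(\Bigl(\frac{\log n}{\log(t_u\Delta\log n)}\Bigr)^{d}\right).
\]
This is tight to within a constant factor when $\log n\le t_u\le n$ and
$\Delta\le t_u^{O(1)}$. It too holds for points and query boxes.

\item {\em Parallel Classification Problem.} Every classifier has
\[
T=\Omega\left(\Bigl(\frac{\log n}{k\log(\sigma w)}\Bigr)^{d-1}\right).
\]
With polylogarithmic $\sigma$ and $w$, and lookups of $O(\log\log n)$
probes, this is $\log^{d-1-o(1)}n$. Lookups of that length achieve
$T=O(\log^{d-1}n\log\log n)$ in linear space.
\end{itemize}

Without subtraction, bounds of this kind are classical. In the semigroup
model Fredman~\cite{Fre81} proved an $\Omega(\log^dn)$ dynamic bound, and
Chazelle~\cite{Cha90} a static bound of
$\Omega((\log n/\log 2\sigma)^{d-1})$. Afshani, Arge, and Larsen~\cite{AAL}
obtained a comparable bound for listing the matching boxes on a pointer
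machine. With subtraction, P\u{a}tra\c{s}cu~\cite{Pat07} proved
$\Omega(\log n/\log\log n)$ in the plane, for near-linear space and
unrestricted coefficients. To our knowledge no superlogarithmic static
bound was known for boxes in any fixed dimension, even for linear space and
coefficients $\pm1$. The closest work is by Golovnev, Posobin, Regev, and
Weinstein~\cite{GPRW}, who broke the logarithmic barrier in the static group
model. Their polynomial bound, also for linear space, concerns specially
constructed convex polygons with an unbounded number of sides.

For dynamic sums in the plane, $\Omega((\log n/\log\log n)^2)$ is known in
the group model~\cite{Pat07} and in the cell-probe model~\cite{Lar12}. In
higher dimensions Willard~\cite{Wil89} allowed subtraction under
restrictions on the stored values. Larsen's discrepancy
method~\cite{Lar14}, in the factorization-norm form of~\cite{MNT}, gives
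$t_ut_q\Delta^4=\Omega(\log^{2d}n)$. That bound says nothing about queries
once $t_u$ or $\Delta$ reaches $\log^{2d}n$, whereas ours depends on these
parameters only through their logarithms. For classification with arbitrary
encoding, the previous bound was P\u{a}tra\c{s}cu's
$\Omega(\log n/\log\log n)$~\cite{Pat11}, which holds for all cell-probe
algorithms and already for $d=2$.

None of our results is a bound for unrestricted cell-probe algorithms.
Section~\ref{sec:conc} discusses what remains.

\subsection{Our Techniques and Further Applications}
\label{sec:tech}

All three proofs end in the same way. To each cell we assign a small set of
filters, its {\em block}, and show that a query can account for a matching
filter only by reading a cell whose block contains it. In our hard
instances two filters so rarely match the same packet that a typical packet
meets no block twice. It must therefore read a separate cell for each of
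many filters. This last step is familiar from the semigroup model and from
indexability theory~\cite{HKMPS}, where the blocks are given. Our
contribution is to find blocks in structures where every cell may depend on
every filter.

For static sums we use the integrality of the query coefficients, as
did~\cite{GPRW}. A bounded integer matrix has few small nonzero singular
values, an observation we take from L\"uck~\cite{Luc}. So, after a small
fraction of the directions in weight space are discarded, the stored values
can be chosen as linear functions of the weights with a small sum of squared
coefficients. The large coefficients define the blocks. For dynamic sums we
discard directions separately for each shape of filter. For classification
we use cell sampling~\cite{PTW,Lar12}, with a case distinction like the one
used for locally decodable codes~\cite{KT}.

The static argument applies to any family of ranges in which pairs of
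elements rarely occur together (Theorem~\ref{thm:general}). In particular,
halfplane range searching in the group model with $\sigma n$ cells requires
query time $\Omega(n^{c/\sigma})$ for an absolute constant $c>0$
(Theorem~\ref{thm:half}). We know of no earlier superlogarithmic bound for
that problem either.

\section{Prefix Filters}
\label{sec:filters}

The {\em shape} of a filter is the vector $\ell$ of its prefix lengths, and
$|\ell|$ is their sum. The $2^{|\ell|}$ filters of shape $\ell$ partition
the packets into equal parts. A random packet always means a uniformly
random one.

\subsection{A Hard Set of Filters}

If two filters of shapes $\ell$ and $\ell'$ intersect, their intersection
is a filter whose shape is the coordinatewise maximum. So if
$\ell'_j\ge\ell_j+D$ for some $j$, then
\begin{equation}\label{eq:pair}
\Pr[\hbox{a random packet matches both filters}]\le 2^{-|\ell|-D}.
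\end{equation}

Let $d\ge2$. For integers $K\ge2$, $D\ge1$, and $v\ge(d-1)KD$, take $U=2^v$
and let $F(K,D,v)$ consist of all filters whose shapes satisfy $|\ell|=v$
and $\ell_1,\ldots,\ell_{d-1}\in\{0,D,\ldots,(K-1)D\}$. Tilings of this kind
are also the hard instances of~\cite{AAL}.

\begin{lemma}\label{lem:hard}
Let $m=K^{d-1}$. The set $F(K,D,v)$ has $N=m2^v$ filters, and every packet
matches exactly $m$ of them. A random packet matches a given filter with
probability $2^{-v}$, and two given distinct filters with probability at
most $2^{-v-D}$.
\end{lemma}

\begin{proof}
There are $m$ shapes, each giving a partition into $2^v$ filters. Distinct
filters of one shape are disjoint, and~(\ref{eq:pair}) applies to filters
of different shapes.
\end{proof}

\subsection{Upper Bounds}
\label{sec:upper}

For comparison we recall the standard constructions. Group the filters by
their first $d-1$ prefixes. A packet is consistent with at most
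$(1+\log U)^{d-1}$ groups, and within a group the problem is
one-dimensional. For classification, each group needs a hash table access
and a predecessor search, which take $O(\log\log U)$ probes in linear total
space~\cite{Wil83}. For sums, store with each filter the total weight of
the filters in its group that contain it. A query then adds one stored
value per group.

For $D\le\log U$, we may round the first $d-1$ prefix lengths up to
multiples of $D$ (or to $\log U$). This splits each filter into at most
$2^{(d-1)D}$ pieces and leaves $O(((\log U)/D)^{d-1})$ groups per packet.
Rounding all $d$ lengths and keeping one counter per piece gives a dynamic
structure with $t_u\le2^{dD}$, $t_q=O(((\log U)/D)^d)$, and $\Delta=1$.

\section{Static Sum Queries}
\label{sec:static}

A {\em range family} is a finite list of subsets of $\{1,\ldots,N\}$. The
elements carry weights, and a query asks for the total weight of a range.
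Let $M$ be the incidence matrix, with a row for each range and a column for
each element. For $m\ge2$, the family is {\em $(m,\lambda)$-spread} if every
range has exactly $m$ elements and a uniformly random range $R$ satisfies
\[
\Pr[i\in R]\le \frac{2m}{N},\qquad
\Pr[i\in R\hbox{ and }j\in R]\le\frac{\lambda}{N}
\qquad\hbox{for all }i\ne j.
\]
By Lemma~\ref{lem:hard}, the sets of filters in $F(K,D,v)$ that match the
individual packets form an $(m,m2^{-D})$-spread family.

Any query can be answered by adding $m$ weights. We will show that, when
$\lambda$ is small, no structure of linear size saves even a factor of two.
Until Theorem~\ref{thm:general}, fix an $(m,\lambda)$-spread family and put
$Z=m\Delta\ge2$. We write $\|\cdot\|_F$ for the Frobenius norm, and use the
fact that multiplication by an orthogonal projection cannot increase it.

\subsection{From Structures to Matrices}

A {\em query matrix} of cost $t$ is a matrix $A$, with a row for each range
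and a column for each cell, such that $M=AB$ for some real matrix $B$, each
row of $A$ has at most $t$ nonzero entries, and all entries of $A$ have
absolute value at most $\Delta$. Range $R$ {\em reads} cell $c$ if
$A_{Rc}\ne0$.

\begin{lemma}\label{lem:linear}
A static structure with $s$ cells, query cost $t$, and coefficient bound
$\Delta$ yields an integer query matrix of cost $t$ with $s$ columns.
\end{lemma}

\begin{proof}
There are finitely many integer matrices $A$ with the required dimensions,
sparsity, and entry bound. For each, the vectors $u$ for which $Mu$ lies in
the column space of $A$ form a subspace of $\R^N$. The struct ure shows that
these subspaces cover all integer vectors. A proper subspace contains fewer
than $N$ of the vectors $(1,j,\ldots,j^{N-1})$, $j=1,2,\ldots$, so one of
the subspaces is all of $\R^N$.
\end{proof}

Call a query matrix {\em balanced} if a random range reads each cell with
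probability at most $m/N$.

\begin{lemma}\label{lem:balance}
After listing every range $N$ times, we can make any query matrix of cost
at most $m$ balanced by adding at most $N$ copies of existing cells. The
nonzero coefficients in each row remain the same.
\end{lemma}

\begin{proof}
The repetition changes no probabilities, and makes the number $Q$ of rows
divisible by $N$. Put $\theta=mQ/N$. Split each column with $f>\theta$
nonzero entries into $\lceil f/\theta\rceil$ columns with at most $\theta$
each, and duplicate the corresponding row of $B$. This adds at most
$\sum f/\theta\le mQ/\theta=N$ columns.
\end{proof}

\subsection{Making the Stored Values Small}

The entries of $B$ may be enormous. We show that this is due to only a
small part of the weight space. Say that $A$ has {\em energy} at most $E$
if there are an orthogonal projection $\Pi$ of $\R^N$, with kernel of
dimension at most $N/32$, and a matrix $B'$ such that
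\[
AB'=M\Pi,\qquad \|B'\|_F^2\le EN.
\]

\begin{lemma}[after L\"uck~\cite{Luc}]\label{lem:eig}
Let $0<\delta<1$. A symmetric positive definite $r\times r$ integer matrix,
with diagonal entries at most $a$, has at most
$r\log(1+a)/\log(1/\delta)$ eigenvalues smaller than $\delta$.
\end{lemma}

\begin{proof}
Suppose that $p$ of the eigenvalues $e_1,\ldots,e_r$ are smaller than
$\delta$. The determinant is a positive integer, and the eigenvalues have
mean at most $a$. By the inequality of arithmetic and geometric means,
\[
1\le\prod_j e_j\le\delta^p\prod_j(1+e_j)\le\delta^p(1+a)^r.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\sigma\ge1$. An integer query matrix $A$ of cost at most $m/2$, with at
most $2\sigma N$ columns, has energy at most $Z^{130\sigma}$.
\end{lemma}

\begin{proof}
Choose rows of $A$ that form a basis of its row space. Let $A_0$ consist of
these $r\le2\sigma N$ rows, and $M_0$ of the same rows of $M$. The integer
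matrix $C=A_0A_0^T$ is positive definite, and its diagonal entries are at
most $m\Delta^2/2\le Z^2-1$. Put $\delta=Z^{-128\sigma}$. By
Lemma~\ref{lem:eig}, at most $N/32$ eigenvalues of $C$ are smaller than
$\delta$. Let $\Pi$ be the orthogonal projection onto the space of vectors
$u$ for which $M_0u$ is orthogonal to their eigenvectors. Its kernel has
dimension at most $N/32$. Define
\[
B'=A_0^TC^{-1}M_0\Pi.
\]
Write $M=AB$. Then $A_0B'=M_0\Pi=A_0B\Pi$. Since every row of $A$ is a
combination of rows of $A_0$, it follows that $AB'=AB\Pi=M\Pi$.

Each column $z$ of $M_0\Pi$ lies in the span of the eigenvectors with
eigenvalue at least $\delta$. So
$\|A_0^TC^{-1}z\|^2=z^TC^{-1}z\le\|z\|^2/\delta$. Summing over columns, and
using $2\sigma\le Z^{2\sigma-1}$ and $m\le Z$,
\[
\|B'\|_F^2\le\|M_0\|_F^2/\delta=rm/\delta
\le2\sigma mZ^{128\sigma}N\le Z^{130\sigma}N.\qedhere
\]
\end{proof}

It matters that the determinant involves only a basis of the rows. There
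are far more ranges than cells, and a bound depending on their number would
be useless.

\subsection{Blocks}

\begin{lemma}\label{lem:blocks}
If an $(m,\lambda)$-spread family has a balanced query matrix of cost at
most $m/2$ and energy at most $E$, where $E\ge1$, then
$\lambda\ge Z^{-12}E^{-2}$.
\end{lemma}

\begin{proof}
Take $\Pi$ and $B'$ from the definition of energy. Call element $i$
{\em weak} if $\Pi_{ii}<1/2$. The numbers $1-\Pi_{ii}$ are nonnegative and
sum to the dimension of the kernel, so at most $N/16$ elements are weak.
Define the block of cell $c$ to be
\[
I_c=\{\,i:\ |B'_{ci}|\ge1/(2Z)\,\}.
\]
With $G=4Z^2E$ we have $\sum_c|I_c|\le GN$. Call a cell {\em large} if
$|I_c|>4mG$, and {\em small} otherwise. For a random range $R$ consider four
events.
\begin{itemize}
\item $R$ contains at least $m/2$ weak elements. Their expected number is
at most $(N/16)(2m/N)=m/8$, so this has probability at most $1/4$.

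\item $R$ reads a large cell. There are at most $N/(4m)$ large cells, so by
balance this has probability at most $1/4$.

\item $R$ contains two elements of the block of some small cell. There are
at most $2mG^2N$ such pairs, so this has probability at most
$2mG^2\lambda$.

\item The sum of $\Pi_{ji}^2$ over ordered pairs of distinct $i,j\in R$
exceeds $1/(16m)$. Its expectation is at most
$(\lambda/N)\|\Pi\|_F^2\le\lambda$, so this has probability at most
$16m\lambda$.
\end{itemize}

Suppose that $\lambda<Z^{-12}E^{-2}$. Since
$6mG^2=96mZ^4E^2\le Z^{12}E^2$, the last two probabilities sum to at most
$3mG^2\lambda<1/2$. Hence some range $R$ avoids all four events. For each
$i\in R$ that is not weak, the Cauchy--Schwarz inequality gives
\[
\sum_cA_{Rc}B'_{ci}=(M\Pi)_{Ri}
=\Pi_{ii}+\sum_{j\in R\setminus\{i\}}\Pi_{ji}\ge\frac12-\frac14 .
\]
The sum on the left has at most $m/2$ nonzero terms, and
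$|A_{Rc}|\le\Delta$. So $R$ reads a cell $c$ with
$|B'_{ci}|\ge1/(2m\Delta)$, that is, with $i\in I_c$. This cell is small, so
its block contains no other element of $R$. More than $m/2$ elements of $R$
are not weak, and therefore $R$ reads more than $m/2$ cells, a
contradiction.
\end{proof}

Together, these lemmas give a bound for any spread family.

\begin{theorem}\label{thm:general}
Let $\sigma\ge1$ and $\lambda<(m\Delta)^{-300\sigma}$. For an
$(m,\lambda)$-spread family on $N$ elements, every static structure with at
most $\sigma N$ cells and coefficient bound $\Delta$ has query cost greater
than $m/2$.
\end{theorem}

\begin{proof}
Otherwise Lemmas~\ref{lem:linear} and~\ref{lem:balance} give a balanced
integer query matrix of cost at most $m/2$ with at most $2\sigma N$ columns.
By Lemmas~\ref{lem:energy} and~\ref{lem:blocks},
$\lambda\ge Z^{-12-260\sigma}\ge Z^{-300\sigma}$.
\end{proof}

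\subsection{Filters, Boxes, and Halfplanes}

\begin{theorem}\label{thm:static}
For $d\ge2$ and any $\sigma,\Delta\ge1$ there is a set of at most $n$
filters, with $U\le n$, for which every static structure with at most
$\sigma n$ cells and coefficient bound $\Delta$ has query cost
\[
\Omega\left(\Bigl(\frac{\log n}{\sigma\log(\Delta\log n)}\Bigr)^{d-1}\right).
\]
\end{theorem}

\begin{proof}
Put $L=\log n$ and
\[
D=\lceil602\,\sigma\log(\Delta L^d)\rceil,\qquad
K=\lfloor L/(2dD)\rfloor,\qquad m=K^{d-1},\qquad
v=\lfloor\log(n/m)\rfloor.
\]
If $K<2$ the claimed bound is a constant, and there is nothing to prove.
Otherwise $2\le m\le L^d$ and $v\ge L/2\ge(d-1)KD$. The set $F(K,D,v)$ has
$N$ filters with $n/2<N\le n$, so the structure has at most $2\sigma N$
cells. The range family is $(m,\lambda)$-spread with
$\lambda=m2^{-D}<(m\Delta)^{-600\sigma}$. By Theorem~\ref{thm:general}, the
query cost exceeds $m/2=\Omega((L/D)^{d-1})$.
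\end{proof}

\begin{corollary}\label{cor:dom}
The bound of Theorem~\ref{thm:static} holds for sums of $n$ weighted points
of $\R^d$ in a query box, even if all queries have the form
$\prod_j(-\infty,y_j]$.
\end{corollary}

\begin{proof}
The indicator function of a filter $\prod_j[a_j,b_j)$ at $y$ is
$\prod_j([a_j\le y_j]-[b_j\le y_j])$. Expand the product, and add the weight
of each filter to each of its $2^d$ corners with the resulting sign. The
total weight of the filters matching $y$ is then the total weight of the
corners in $\prod_j(-\infty,y_j]$. Apply the theorem to
$\lfloor n/2^d\rfloor$ filters, with $2^{d+1}\sigma$ in place of $\sigma$.
\end{proof}

\begin{theorem}\label{thm:half}
For any $\sigma\ge1$ there is a set of at most $n$ points in the plane for
which every static structure for halfplane sums with at most $\sigma n$
cells has $\max\{t,\Delta\}=\Omega(n^{1/(1300\sigma)})$.
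\end{theorem}

\begin{proof}
Put $m=\lfloor n^{1/(1300\sigma)}\rfloor$; we may assume that $m\ge4$. Put
$g=\lfloor n/(2m^2)\rfloor$. We use the usual grid construction for
point--line incidences. The points are
$\{0,\ldots,m-1\}\times\{0,\ldots,2mg-1\}$, and their number $N=2m^2g$
satisfies $n/2<N\le n$. The ranges are the $mg^2$ lines with integer slope
in $[0,g)$ and integer intercept in $[0,mg)$. Each line contains $m$ points.
A point lies on at most $g$ lines, a fraction $2m/N$ of them, and two points
lie on at most one. So the family is $(m,\lambda)$-spread with
$\lambda=2m/g\le8m^3/n<m^{-1200\sigma}$.

The sum on a line is the difference of two halfplane sums. If $t\le m/4$ and
$\Delta\le m/2$, we obtain a structure for lines with at most $2\sigma N$
cells, query cost at most $m/2$, and coefficient bound $m$. This contradicts
Theorem~\ref{thm:general}.
\end{proof}

\subsection{Larger Space}

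Theorem~\ref{thm:static} gives the exponent $d-1-o(1)$ whenever
$\sigma$ and $\log\Delta$ are $\log^{o(1)}n$. Larger space can be handled
under a condition on what is stored. For $\gamma\ge1$, call $B$
{\em $\gamma$-tame} if $B=B_1B_2$, where the rows of $B_1$ have Euclidean
norm at most $\gamma$ and the columns of $B_2$ have norm at most $1$. (This
is the factorization norm used in~\cite{MNT}.)

For example, suppose that each cell stores the total weight of the filters
whose $2d$ endpoints lie in given intervals, or a signed sum of
polylogarithmically many such totals. The structures of
Section~\ref{sec:upper} have this form. Factoring through the canonical
subsets of a $2d$-dimensional range tree shows that $B$ is then
$\log^{O(1)}n$-tame.

\begin{theorem}\label{thm:tame}
For $d\ge2$ and any $\sigma,\gamma,\Delta\ge1$ there is a set of at most $n$
filters with the following property. Every real query matrix $A$ with at
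most $\sigma n$ columns, such that $M=AB$ for a $\gamma$-tame $B$, has cost
$\Omega((\log n/\log(\sigma\gamma\Delta\log n))^{d-1})$.
\end{theorem}

\begin{proof}
Use the filters from the proof of Theorem~\ref{thm:static}, with $D$ a
sufficiently large multiple of $\lceil\log(\sigma\gamma\Delta L)\rceil$, and
suppose that the cost is at most $m/2$. Balancing only duplicates rows of
$B$, so it preserves tameness, and it leaves at most $4\sigma N$ cells. Since
$\|B_2\|_F^2\le N$, at most $N/32$ singular values of $B_2$ exceed
$\sqrt{32}$. Let $\Pi$ project onto the orthogonal complement of their right
singular vectors. Every row of $B\Pi$ has squared norm at most $32\gamma^2$,
so the energy is at most $128\sigma\gamma^2$. Lemma~\ref{lem:blocks} gives
$m2^{-D}\ge(m\Delta)^{-12}(128\sigma\gamma^2)^{-2}$, contrary to the choice
of $D$.
\end{proof}

For polylogarithmic $\gamma$ and $\Delta$, this matches the tradeoff of
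Section~\ref{sec:upper} whenever $\log n\le\sigma\le n$.

\section{Dynamic Sum Queries}
\label{sec:dynamic}

A dynamic structure is a factorization $M=AB$ in which rows of $A$ have at
most $t_q$ nonzero entries, columns of $B$ have at most $t_u$, and all
entries have absolute value at most $\Delta$. To gain the extra logarithm we
use filters of many different volumes. The cells can no longer be balanced
for all volumes at once, so we use a separate projection for each shape to
remove the cells that are read too often.

\begin{theorem}\label{thm:dynamic}
For any $t_u,\Delta\ge1$ there is a set of at most $n$ filters, with
$U\le n$, for which every dynamic structure with these parameters has
$t_q=\Omega((\log n/\log(t_u\Delta\log n))^d)$.
\end{theorem}

\begin{proof}
Put $L=\log n$, $D=\lceil\log(256L^{8d}t_u^2\Delta^8)\rceil$,
$K=\lfloor L/(dD)\rfloor$, and $m=K^d\le L^d$. We may assume that $K\ge2$.
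Take $U=2^{KD}$ and all filters with shapes in $\{0,D,\ldots,(K-1)D\}^d$.
There are at most $2^{dKD}\le n$ filters, and each packet matches one of
each of the $m$ shapes. Suppose that $t_q\le m/2$.

Fix a shape $\ell$. Let $n_\ell=2^{|\ell|}$, and let $M_\ell$ and $B_\ell$
consist of the $n_\ell$ columns of $M$ and $B$ for this shape. Call a cell
{\em $\ell$-popular} if a random packet reads it with probability greater
than $16m/n_\ell$. At most $n_\ell/16$ cells are $\ell$-popular. Let
$\Pi^\ell$ be the orthogonal projection onto the vectors $u\in\R^{n_\ell}$
for which $B_\ell u$ vanishes on these cells. Call a filter $i$ of shape
$\ell$ {\em weak} if $\Pi^\ell_{ii}<1/2$. As before, at most $n_\ell/8$ are
weak. Define the blocks
\[
I_c^\ell=\{\,i:\ |(B_\ell\Pi^\ell)_{ci}|\ge1/(m\Delta)\,\}.
\]
They are empty for $\ell$-popular cells. Since
$\|B_\ell\|_F^2\le n_\ell t_u\Delta^2$, we have
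$\sum_c|I_c^\ell|\le Gn_\ell$, where $G=m^2t_u\Delta^4$. If packet $y$
matches filter $i$ of shape $\ell$, then it matches no other filter of that
shape, so
\[
\sum_cA_{yc}(B_\ell\Pi^\ell)_{ci}=(M_\ell\Pi^\ell)_{yi}=\Pi^\ell_{ii}.
\]
Unless $i$ is weak, $y$ therefore reads a cell $c$ with $i\in I_c^\ell$.

Call a cell {\em large} if $|I_c^\ell|>64m^2G$ for some $\ell$. Call two
filters of different shapes {\em linked} if they lie in blocks of a common
cell that is not large. For a random packet consider three events.
\begin{itemize}
\item It matches at least $m/2$ weak filters. The expected number is at most
$m/8$, so this has probability at most $1/4$.

\item It reads a large cell. Each shape $\ell$ makes at most
$n_\ell/(64m^2)$ cells large, and none of these is $\ell$-popular. Summing
over shapes, this has probability at most $1/4$.

\item It matches two linked filters. Given two shapes, name them so that
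$\ell'_j\ge\ell_j+D$ for some $j$. They have at most $Gn_\ell\cdot64m^2G$
linked pairs, and by~(\ref{eq:pair}) each pair is matched with probability
at most $2^{-D}/n_\ell$. Summing over pairs of shapes, this has probability
at most $64m^4G^22^{-D}\le1/4$.
\end{itemize}
Some packet avoids all three. It reads a different cell for each of more
than $m/2$ filters, a contradiction. Hence $t_q>m/2$.
\end{proof}

The reduction of Corollary~\ref{cor:dom} multiplies $t_u$ and $\Delta$ by at
most $2^d$, so the theorem also holds for weighted points and query boxes.

\section{Packet Classification}
\label{sec:lookup}

We now drop all algebraic assumptions about the memory. We prove the bound
for an easier task, in which each lookup says only yes or no, and some
lookup must say yes if and only if the packet matches a stored filter. The
plan is to show that, if there are too few probes, a small sample of the
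memory reveals more about the stored filters than its size allows.

\subsection{Sampling the Memory}

Let $d\ge2$, let $C$ be a sufficiently large constant, and put
\[
D=\lceil Ck\log(\sigma w)\rceil,\qquad K=\lfloor(\log n)/(dD)\rfloor,\qquad
m=K^{d-1},\qquad v=\lceil\log(mn)\rceil.
\]
We may assume that $K\ge2$. Then $m\le w^d$, and $F=F(K,D,v)$ has
$N=m2^v\le2m^2n$ filters. Suppose that a classifier with $s=\sigma n$ cells
and cost $T\le m/100$ works for every $n$-element subset of $F$. We may
assume that no lookup probes a cell twice. Set
\[
p=\frac1{1000\sigma w},\qquad \eta_1=\frac{p^k}{1600k},\qquad
\eta=\frac{\eta_1}{4m},\qquad \eta_0=\eta p^k.
\]
Since $\log(1/\eta_0)=O(k\log(\sigma w))$, we can choose $C$, depending only
on $d$, so that
\begin{equation}\label{eq:D}
2^D\ge2000\,m^6w/\eta_0^2.
\end{equation}

Fix a stored set $X\subset F$. Let $\mu_c$ be the expected number of lookups
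of a random packet that probe cell $c$, so that $\sum_c\mu_c\le m$. Call $c$
{\em popular} if $\mu_c>1000mw/n$; there are at most $n/(1000w)$ popular
cells. The {\em path} of a lookup is the sequence of unpopular cells that it
probes, followed by a symbol $\top$ if it says yes. For a filter $i\in F$,
and $c$ an unpopular cell or $\top$, let $f_i(c)$ be the expected number of
paths containing $c$, for a random packet that matches $i$.

Now sample each unpopular cell independently with probability $p$. Define
$\hat f_i(c)$ in the same way as $f_i(c)$, except that a path with $j$ cells
before $c$ counts $p^{-j}$ if all of these $j$ cells are sampled, and counts
zero otherwise. Then
\begin{equation}\label{eq:hat}
\Ex\,\hat f_i(c)=f_i(c),\qquad 0\le\hat f_i(c)\le p^{-k}f_i(c).
\end{equation}
The {\em score} of $i$ is the sum of those values $\hat f_i(c)$ that are at
least $\eta$.

All scores can be computed from the addresses and contents of the popular
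and sampled cells, marked to show which are which. Indeed, we simulate every
lookup of every packet until it finishes or requests a cell that we do not
have. This reveals precisely the entries of each path whose predecessors are
all sampled.

\subsection{Scores of Typical and Stored Filters}

\begin{lemma}\label{lem:typical}
The expected score, averaged over all filters of $F$, is at most $3/100$.
\end{lemma}

\begin{proof}
Define the block $I_c=\{i:f_i(c)\ge\eta_0\}$. By~(\ref{eq:hat}), $c$ can
contribute to the score of $i$ only if $i\in I_c$, and its expected
contribution is at most $f_i(c)$. Choosing a random filter and then a packet
matching it is the same as choosing a random packet $y$ and then a member of
its set $R_y$ of $m$ matching filters. So the average is at most
\begin{equation}\label{eq:avg}
\frac1m\,\Ex_y\sum_{\text{paths of }y}\ \sum_{c\text{ on the path}}
|R_y\cap I_c|.
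\end{equation}
A packet has at most $T$ lookups, and matches a stored filter with
probability at most $n2^{-v}\le1/m$. The terms with $c=\top$ therefore
contribute at most $T/m$.

For an unpopular cell $c$ we have $\sum_if_i(c)=N\mu_c$, and so
$|I_c|\le N\mu_c/\eta_0\le2000m^3w/\eta_0$. These blocks have total size at
most $Nm/\eta_0$. By Lemma~\ref{lem:hard} and~(\ref{eq:D}), the probability
that $R_y$ contains two elements of one of them is at most
\[
\frac{Nm}{\eta_0}\cdot\frac{2000m^3w}{\eta_0}\cdot2^{-v-D}\le\frac1m .
\]
For each packet there are at most $T$ terms with $c\ne\top$. Each is at most
$m$ in this exceptional case and at most $1$ otherwise. Hence
(\ref{eq:avg}) is at most $3T/m\le3/100$.
\end{proof}

\begin{lemma}\label{lem:stored}
Each stored filter has score at least $1/2$ with probability at least
$99/100$.
\end{lemma}

\begin{proof}
Let $i\in X$, and let $H$ consist of $\top$ and the unpopular cells with
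$f_i(c)\ge\eta_1$. Then $|H|\le1+T/\eta_1\le m/\eta_1$. For each packet $y$
matching $i$, choose a lookup that says yes, and let $\pi_y$ be the set of
cells on its path before the first member of $H$. Put
$W_y=p^{-|\pi_y|}$ if all of $\pi_y$ is sampled and $W_y=0$ otherwise. Let
$W$ be the average of $W_y$ over these packets. Then $\Ex W=1$ and
$\sum_{c\in H}\hat f_i(c)\ge W$.

The covariance of $W_y$ and $W_{y'}$ is $p^{-|\pi_y\cap\pi_{y'}|}-1$. The set
$\pi_y$ has at most $k$ cells, none in $H$, so it meets $\pi_{y'}$ for at
most a fraction $k\eta_1$ of the packets $y'$. Thus the variance of $W$ is at
most $k\eta_1p^{-k}=1/1600$. By Chebyshev's inequality, $W\ge3/4$ with
probability at least $99/100$. Omitting the terms smaller than $\eta$ from
$\sum_{c\in H}\hat f_i(c)$ loses at most $|H|\eta\le1/4$.
\end{proof}

\subsection{The Classification Bound}

\begin{theorem}\label{thm:lookup}
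Let $d\ge2$. A classifier for sets of $n$ filters, with $\sigma n$ cells of
$w$ bits and lookups of at most $k$ probes, has worst-case cost
$T=\Omega((\log n/(k\log(\sigma w)))^{d-1})$. This holds with
$U\le n\log^{O(1)}n$, and even for deciding whether any filter matches.
\end{theorem}

\begin{proof}
It suffices to refute the assumption $T\le m/100$. For a stored set $X$, let
$Y$ be the set of filters with score at least $1/2$. By
Lemmas~\ref{lem:typical} and~\ref{lem:stored}, $\Ex|Y|\le6N/100$ and
$\Ex|X\setminus Y|\le n/100$. By Markov's inequality there is a sample of at
most $4ps$ cells for which
\[
|Y|\le N/4,\qquad |X\setminus Y|\le n/25.
\]
There are then at most $n/(200w)$ popular and sampled cells. Each is
described by $2w+1\le3w$ bits, and together they determine $Y$. As $X$
varies, at most $2^{n/50}$ sets $Y$ arise in this way.

On the other hand, fix a set $Y$ of at most $N/4$ filters, and draw $n$
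distinct filters from $F$ at random. Any $j$ specified draws all lie in $Y$
with probability at most $4^{-j}$. So the probability that at least $24n/25$
of the draws lie in $Y$ is at most $2^n4^{-24n/25}=2^{-23n/25}$. Since
$2^{n/50}2^{-23n/25}<1$, some set $X$ has no suitable $Y$, a contradiction.
\end{proof}

\section{Concluding Remarks}
\label{sec:conc}

Each additional header field costs a logarithmic factor, up to powers of
$\log\log n$, for linear-space structures that add and subtract, for dynamic
linear structures with polylogarithmic update time and coefficients, and for
classifiers built from short independent lookups. The first two statements
also hold for orthogonal range searching.

Each bound has a limit. Theorem~\ref{thm:static} becomes trivial at space
$n\log n/\log\log n$, and beyond that we have only
Theorem~\ref{thm:tame}. Both sum bounds become trivial when $\Delta$ is
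polynomial in $n$, so they do not cover queries that build huge coefficients
by repeated doubling. They also say nothing about arithmetic in a finite
field. Theorem~\ref{thm:lookup} becomes trivial when a single lookup may make
$\log n/\log\log n$ probes.

Removing these restrictions altogether faces known obstacles. Sufficiently
high polylogarithmic static bounds with arbitrary coefficients would yield
new rigid matrices~\cite{DGW}, and explicit dynamic cell-probe bounds
currently stop near $\log^2n$~\cite{Lar12,Ko}. In particular, the conjecture
of Chan, Nekrich, Rahul, and Tsakalidis~\cite{CNRT}, that their
three-dimensional stabbing structure is optimal on the word RAM, remains
open. A nearer goal is to extend Theorem~\ref{thm:static} to space
$n\log^{O(1)}n$ with no assumption on the stored values.

\end{document}
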